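\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\sC}{\mathscr{C}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\bu}{\mathbf{u}}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\FMod}{FMod}
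\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Arf}{Arf}

\title[Quasi-isometric rigidity of framed mapping class groups]{Quasi-isometric rigidity of framed mapping class groups and the monodromy of strata}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that framed mapping class groups of surfaces of genus at least 8 are quasi-isometrically rigid. Up to left translation and bounded error, every quasi-isometry between two of them is induced by a homeomorphism of framed surfaces. It follows that any finitely generated group quasi-isometric to one of these groups is virtually isomorphic to it, and that a non-hyperelliptic component of a stratum of abelian differentials of genus at least 8 is determined by the quasi-isometry type of its monodromy group.
\end{abstract}

\maketitle

\section{Introduction}

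An abelian differential trivializes the tangent bundle of its underlying surface away from the zeros. This framing $\phi$ is carried along when the differential moves in its stratum. The monodromy of a stratum component therefore lies in the \emph{framed mapping class group} $\FMod(S,\phi)$, the stabilizer of $\phi$ in the mapping class group $\Mod(S)$ of the punctured surface. Calderon and Salter proved that for non-hyperelliptic components of genus at least $5$, the monodromy group is all of $\FMod(S,\phi)$ \cite{CS}.

Much of the work on the topology of strata compares them with the moduli space of curves. The comparison has limits: the Kontsevich--Zorich conjecture that strata are aspherical was recently disproved \cite{CHQY}. Calderon and Russell proposed to test it through coarse geometry \cite{CR}. They asked how closely $\FMod(S,\phi)$ resembles $\Mod(S)$, and showed that its natural curve graph is hierarchically hyperbolic.

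The central coarse-geometric theorem about $\Mod(S)$ is its quasi-isometric rigidity, due to Hamenst\"adt \cite{Ham} and to Behrstock, Kleiner, Minsky, and Mosher \cite{BKMM}: the surface and its homeomorphisms can be recovered from the large-scale geometry of the group. This leads to the following problem.

\begin{question}\label{Q:main}
Can the framed surface $(S,\phi)$ and its symmetries be recovered from the large-scale geometry of $\FMod(S,\phi)$?
\end{question}

\subsection{Coarse rigidity and strata}
We answer Question \ref{Q:main} for every framing of every surface of genus at least $8$.

Give the extended mapping class group $\Mod^\pm(S)$ a word metric $d$, and give each subgroup the restricted metric. Let $\rho\colon[0,\infty)\to[0,\infty)$ be nondecreasing. A map $f$ between two such subgroups is a \emph{$\rho$--coarse embedding} if
\[d(f(x),f(y))\le\rho(d(x,y))\quad\text{and}\quad d(x,y)\le\rho\big(d(f(x),f(y))\big)\]
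for all $x,y$. It is a \emph{$\rho$--coarse equivalence} if its image is also $\rho(0)$--dense. When the subgroups are finitely generated, any quasi-isometry between their own word metrics is a coarse equivalence, with $\rho$ controlled by the quasi-isometry constants. By \cite{CS}, finite generation holds for the framings that come from non-hyperelliptic strata.

A homeomorphism $h\colon(S,\phi)\to(S',\phi')$ is \emph{framed} if it preserves orientation and all winding numbers, or reverses orientation and negates all winding numbers. It may permute the punctures. The framed self-homeomorphisms form a group $\FMod^\pm(S,\phi)$, in which $\FMod(S,\phi)$ has finite index.

\begin{maintheorem}\label{mainthm:maps}
Let $(S,\phi)$ and $(S',\phi')$ be framed surfaces of genus at least $8$. For each $\rho$ there is a constant $C$ with the following property. For every $\rho$--coarse equivalence $f\colon\FMod(S,\phi)\to\FMod(S',\phi')$ there is a framed homeomorphism $h\colon S\to S'$ such that
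\[d\big(f(x),\,f(1)\,hxh^{-1}\big)\le C\quad\text{for all }x\in\FMod(S,\phi).\]
\end{maintheorem}

As usual, a uniform description of quasi-isometries determines all groups with the same geometry.

\begin{maintheorem}\label{mainthm:groups}
Let $(S,\phi)$ have genus at least $8$, and suppose that $\FMod(S,\phi)$ is finitely generated. Then its quasi-isometry group is $\FMod^\pm(S,\phi)$. Every finitely generated group quasi-isometric to $\FMod(S,\phi)$ admits a homomorphism to $\FMod^\pm(S,\phi)$ with finite kernel and finite-index image.
\end{maintheorem}

In particular, coarse geometry detects the genus, the order of each zero, and the parity of the spin structure.

\begin{maincorollary}\label{maincor:strata}
Two non-hyperelliptic components of strata of abelian differentials, each of genus at least $8$, have quasi-isometric monodromy groups if and only if they are equal.
\end{maincorollary}

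\begin{remark}
The proofs of rigidity for $\Mod(S)$ in \cite{BKMM,Bow18,BHS21} rest on its hierarchical geometry, which gives control over top-dimensional quasi-flats. They do not apply to $\FMod(S,\phi)$, whose quasi-flats are a priori only coarsely embedded in $\Mod(S)$. Moreover, $\FMod(S,\phi)$ is not normal and has infinitely many orbits of curves, and whether a subsurface supports many of its elements depends on the framing as well as on the topological type. Our argument needs no information about the distortion of $\FMod(S,\phi)$.
\end{remark}

\begin{remark}
Along the way we obtain an obstruction to coarse embeddings. For $S=S_{g,n}$, put $w(S)=3g-3+n$ if $\phi$ has spin type and $\Arf(\phi)\not\equiv g \pmod 2$, and put $w(S)=3g-2+n$ otherwise. In genus at least $8$, a coarse embedding $\FMod(S,\phi)\to\FMod(S',\phi')$ forces $w(S)\le w(S')$ (Proposition \ref{prop:tilemap}). So if a stratum has an even and an odd component, the monodromy group of one of them does not coarsely embed in that of the other.
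\end{remark}

\begin{remark}
The bound $g\ge 8$ comes from the surface topology in Sections \ref{sec:tiles} and \ref{sec:curves}. We have no reason to think that it is sharp, and we do not treat smaller genus.
\end{remark}

The closest earlier work is as follows. Bowditch proved rigidity of the Weil--Petersson metric by studying products of trees in its asymptotic cones \cite{Bow20}, and we use his theorem on such products \cite{Bow18}. Exponential growth has been used to keep coarse embeddings from collapsing by Bensaid \cite{Ben}. Hagen and Sisto \cite{HS} use the largest number of factors in a coarsely embedded product of trees to distinguish various subgroups of mapping class groups up to quasi-isometry. The integer $w(S)$ is a refinement of an invariant of this kind, but by itself it says little about $(S,\phi)$ and nothing about individual quasi-isometries. Our passage from subsurfaces to separating curves follows the broad plan of Brendle and Margalit \cite{BM}, whose theorem concerns $\Mod(S)$--invariant complexes on closed surfaces. Heptagons in a seven-holed sphere also play a role in \cite{Bow16}.

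\subsection{Outline of proof and paper}
Write $G=\FMod(S,\phi)$. In Section \ref{sec:tiles} we assign a weight to each subsurface. The connected subsurfaces that support free subgroups of $G$ are those of weight at least $2$, and at most $b=\lfloor w(S)/2\rfloor$ of them are disjoint. We single out certain subsurfaces of weight $2$, called \emph{tiles}, that are held in place by the subsurfaces around them. When $w(S)$ is odd, a family of $b$ disjoint subsurfaces has room to slide, and we take up this room with an odd cycle.

In Section \ref{sec:model} we pass to Vokes's model graph $\cK$ for the subsurfaces of weight at least $2$. This graph has rank $b$. Its witness set is not $\Mod(S)$--invariant, but Calderon and Russell observed that invariance is not needed. The main estimate is that paths in $G$ making little progress in $\cK$ have few possible endpoints.

In Section \ref{sec:trees} we use this estimate to show that a coarse embedding does not collapse a \emph{random} subproduct of a product of $b$ free groups. Bowditch's theorem then applies at every large scale. Since tiles cannot slide, the conclusions at different scales agree, and we obtain a map from tiles to tiles.

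In Section \ref{sec:curves} we show that for a coarse equivalence this map induces an isomorphism of complexes of separating curves. A theorem of Kida \cite{Kida} then supplies the homeomorphism.

\section{Surfaces, framings, and tiles}\label{sec:tiles}

Throughout, $S=S_{g,n}$ is an oriented surface of genus $g\ge8$ with $n\ge1$ punctures, $\phi$ is a framing of $S$, and $G=\FMod(S,\phi)$. Elements of $\Mod(S)$ preserve orientation and fix each puncture.

Fix a finite-area hyperbolic metric and realize all curves (simple, essential, and non-peripheral) as geodesics. A \emph{subsurface} is a union of components of the complement of a possibly empty multicurve. Subsurfaces are thus open sets, and containment and disjointness have their literal meanings. We write $Y^c=S\setminus\overline Y$.

A \emph{domain} is a connected subsurface other than a pair of pants. A \emph{torus} is a domain of genus one and Euler characteristic $-1$. A \emph{side} is a component of the complement of a separating curve. The \emph{span} of a family of subsurfaces is the smallest subsurface containing them all. It is the span of a finite subfamily, it is connected if their union is, and it is disjoint from any subsurface that is disjoint from each of them.

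\subsection{Framings and winding numbers}
We identify a framing with its winding number function on oriented simple closed curves. The difference of two framings is given by a homomorphism $H_1(S;\ZZ)\to\ZZ$. A curve is \emph{admissible} if it is nonseparating and has winding number $0$.

Let $Y$ be a connected subsurface of genus $k\ge2$. The restriction $\phi|_Y$ has \emph{spin type} if the loops around all ends of $Y$ have odd winding number. In this case
\[\Arf(\phi|_Y)=\sum_{i=1}^k(\phi(a_i)+1)(\phi(b_i)+1)\bmod 2\]
is independent of the geometric symplectic basis $a_1,b_1,\dots,a_k,b_k$ of $Y$. We use the following facts, due to Humphries--Johnson \cite{HJ} and Kawazumi \cite{Kaw}; see \cite[Lemmas 2.2 and 2.8]{CR}.

\begin{lemma}\label{lem:framing}
\leavevmode
\begin{enumerate}
\item For oriented curves $a$ and $c$, we have $\phi(T_a(c))=\phi(c)+\langle c,a\rangle\phi(a)$.
\item The winding numbers of the loops around the ends of a subsurface $Y$, oriented with $Y$ on the left, sum to $\chi(Y)$.
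\item If $Y$ is connected of genus $k\ge2$, then any $2k$ integers are the winding numbers of a geometric symplectic basis of $Y$, provided that they give the correct Arf invariant when $\phi|_Y$ has spin type.
\end{enumerate}
\end{lemma}

By (1), $G$ contains the twists in all separating and admissible curves, and it contains no nontrivial power of any other Dehn twist.

\begin{lemma}\label{lem:torus}
In a torus $W$, either every curve is admissible or exactly one is.
\end{lemma}

\begin{proof}
Let $\ell\colon H_1(W;\ZZ)\to\ZZ$ be the homomorphism that agrees with $\phi$ on a geometric symplectic basis $a_1,b_1$. The twists in $a_1$ and $b_1$ generate a group that is transitive on the oriented curves of $W$. By Lemma \ref{lem:framing}(1), they preserve the set of curves $c$ with $\phi(c)=\ell([c])$. So $\phi=\ell$ on $W$, and the two alternatives are $\ell=0$ and $\ell\ne0$.
\end{proof}

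We call the torus \emph{admissible} in the first case and \emph{inadmissible} in the second.

\begin{lemma}\label{lem:determines}
If every $\phi$--admissible curve is admissible for a framing $\phi'$ of $S$, then $\phi'=\phi$.
\end{lemma}

\begin{proof}
It suffices to show that admissible curves generate $H_1(S;\ZZ)$. This group is generated by nonseparating curves, and each of these lies in a subsurface $Y$ of genus $g$ with one end. By Lemma \ref{lem:framing}(3), $Y$ has a geometric symplectic basis on which $\phi$ vanishes, except that possibly $\phi(b_g)=1$. In that case Lemma \ref{lem:framing}(2) shows that a suitable connected sum of $b_g$ and $a_1$ is admissible. So admissible curves generate $H_1(Y;\ZZ)$.
\end{proof}

\subsection{Weights}
For a subsurface $Y$, let $t(Y)$ be the largest number of disjoint admissible tori in $Y$. Define the \emph{weight} of $Y$ by
\[w(Y)=|\chi(Y)|+t(Y).\]
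Weight is $G$--invariant. It is also superadditive: if $Y_1,\dots,Y_r\subseteq Y$ are pairwise disjoint, then $\sum w(Y_i)\le w(Y)$. If $Y$ is connected of genus $k\ge2$, then Lemma \ref{lem:framing}(3) gives
\begin{equation}\label{eq:t}
t(Y)=\begin{cases}k-1&\text{if $\phi|_Y$ has spin type and }\Arf(\phi|_Y)\not\equiv k\pmod 2,\\ k&\text{otherwise.}\end{cases}
\end{equation}
So $w(S)$ is the integer defined in the introduction. Write
\[w(S)=2b+\sigma,\qquad \sigma\in\{0,1\}.\]
A domain is \emph{heavy} if its weight is at least $2$, that is, if it is not an inadmissible torus. At most $b$ heavy domains can be pairwise disjoint.

\begin{lemma}\label{lem:support}
Every heavy domain $W$ supports a rank two free subgroup of $G$, and an element of $G$ that is pseudo-Anosov on $W$.
\end{lemma}

\begin{proof}
If $W$ is an admissible torus, then $G$ contains the twists in all curves of $W$. Otherwise $W$ contains a four-holed sphere. Let $c$ and $e$ be distinct curves in this sphere. Their twists generate a free group, and $\langle c,e\rangle=0$. By Lemma \ref{lem:framing}(1), the effect of an element of this group on any winding number depends only on its two exponent sums. So its commutator subgroup lies in the normal subgroup $N$ of $\Mod(S)$ that preserves every framing.

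The elements of $N$ supported on $W$ therefore restrict to an infinite normal subgroup of $\Mod(W)$. Such a subgroup contains a pseudo-Anosov element \cite{Iva}.
\end{proof}

A \emph{block} is a domain of weight $2$ that is not properly contained in another one.

\begin{lemma}\label{lem:block}
A domain of weight $2$ lies in a unique block, and is dense in it. If two heavy domains span a subsurface of weight at most $2$, then they lie in a common block.
\end{lemma}

\begin{proof}
Suppose $V\subsetneq V'$ both have weight $2$. Any domain properly containing an admissible torus has weight at least $3$, so $\chi(V)=\chi(V')=-2$. Hence $V'$ is obtained from $V$ by adding curves that have $V$ on both sides. There is at most one such curve, since $S$ is not closed of genus two. This proves the first assertion. For the second, the two domains intersect by superadditivity, so their span is a domain of weight $2$.
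\end{proof}

\subsection{Tiles}
A \emph{heptagon} is a family of heavy domains $A_j$, indexed by $j\in\ZZ/7$, with $A_j\cap A_{j+1}=\emptyset$ for all $j$. Every seven-holed sphere contains one: arrange the holes on a circle, and let $A_j$ enclose the holes numbered $3j$, $3j+1$, and $3j+2$.

\begin{lemma}\label{lem:heptagon}
If a subsurface $X$ is disjoint from every member of a heptagon, then $w(X)\le w(S)-5$.
\end{lemma}

\begin{proof}
Suppose $w(X)\ge w(S)-4$. The span of $A_{j-1}$ and $A_{j+1}$ is disjoint from $X$ and from $A_j$, so it has weight at most $2$. By Lemma \ref{lem:block}, $A_{j-1}$ and $A_{j+1}$ lie in the same block. Since $7$ is odd, one block contains every $A_j$. But a block cannot contain two disjoint heavy domains.
\end{proof}

\begin{definition}\label{def:tile}
A \emph{pinning} of a heavy domain $U$ consists of the following data.
\begin{itemize}
\item If $\sigma=0$: heavy domains $U_2,\dots,U_b$ such that $U,U_2,\dots,U_b$ are pairwise disjoint.
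\item If $\sigma=1$: heavy domains $U_2,\dots,U_{b-2}$ and a heptagon $(A_j)$ such that, for each $j$, the domains $U,U_2,\dots,U_{b-2},A_j,A_{j+1}$ are pairwise disjoint.
\end{itemize}
A \emph{tile} is a block that has a pinning. We write $\cT(Y)$ for the set of tiles contained in $Y$.
\end{definition}

The set of tiles is $G$--invariant. Note that any two domains required to be disjoint in Definition \ref{def:tile} belong to a family of $b$ pairwise disjoint heavy domains.

\begin{lemma}\label{lem:pinning}
Two heavy domains that have a common pinning lie in a common tile.
\end{lemma}

\begin{proof}
Their span $X$ is disjoint from every member of the pinning. If $\sigma=0$, then $w(X)\le 2b-2(b-1)=2$. If $\sigma=1$, then Lemma \ref{lem:heptagon} applied to $X\cup U_2\cup\dots\cup U_{b-2}$ gives $w(X)\le(2b+1)-5-2(b-3)=2$. By Lemma \ref{lem:block}, $X$ is dense in a block, which therefore has the same pinning.
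\end{proof}

\begin{lemma}\label{lem:manytiles}
Every admissible torus is a tile. In particular, a connected subsurface of genus $k\ge2$ contains $k-1$ disjoint tiles.
\end{lemma}

\begin{proof}
An admissible torus $U$ is a block. Its complement has spin type exactly when $S$ does, and in that case their Arf invariants differ by $1$. So \eqref{eq:t} shows that $U$ belongs to a family of $t(S)$ disjoint admissible tori. The complement $Y$ of this family is connected, has at least eight ends, and satisfies $|\chi(Y)|+2t(S)=2b+\sigma$.

A connected surface with even negative Euler characteristic can be cut into four-holed spheres. Indeed, take a pants decomposition whose dual graph has a Hamiltonian path, and merge consecutive pairs of pants. If $\sigma=0$, apply this to $Y$. If $\sigma=1$, first cut off a seven-holed sphere containing six ends of $Y$, choose a heptagon in it, and apply this to the remainder. Together with the other tori, these domains pin $U$.
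\end{proof}

\begin{lemma}\label{lem:fill}
Suppose a connected subsurface $Y$ contains a tile. Then the tiles in $Y$ have connected union and span $Y$. If $Y$ is not itself a tile, then it is filled by boundary curves of finitely many of them.
\end{lemma}

\begin{proof}
Assume $Y$ is not a tile, and let $U,U'\in\cT(Y)$. They have boundary curves $c,c'$ lying in $Y$. Take $h\in G$ supported and pseudo-Anosov on $Y$. For large $k$, the curve $h^k(c)$ fills $Y$ together with either $c$ or $c'$. In particular the tile $h^k(U)$ meets both $U$ and $U'$.
\end{proof}

\section{The geometric model and its growth}\label{sec:model}

We now introduce a graph that records only projections to heavy domains, and we bound the number of points of $G$ that it fails to tell apart.

\subsection{Subsurface projections}
Fix a marking of $S$ with base pants decomposition $P_0$. For $x\in\Mod^\pm(S)$ and a domain $V$, let $\pi_V(x)$ be the projection of $xP_0$ to the curve graph $\sC(V)$. For an annulus $V$, project the translated marking instead. Let $d_V$ denote the diameter of the union of two projections. Put $[r]_K=r$ if $r\ge K$, and $[r]_K=0$ otherwise. A multicurve \emph{cuts} $V$ if it has nonempty projection to $V$.

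The graphs $\sC(V)$ are uniformly hyperbolic, and the maps $\pi_V$ are uniformly coarsely Lipschitz \cite{MM1,MM2}. There is a constant $K_0$, larger than the diameter of any $\pi_V(x)$, for which the following hold.

\begin{enumerate}
\item[(P1)] If two domains $V,W$ intersect and are not nested, then $d_V(x,\partial W)\le K_0$ or $d_W(x,\partial V)\le K_0$ \cite{Beh}.
\item[(P2)] Let $W$ be a domain whose boundary cuts a domain or annulus $V$. If a geodesic from $\pi_V(x)$ to $\pi_V(y)$ stays more than $K_0$ away from $\pi_V(\partial W)$, then $d_W(x,y)\le K_0$. This combines Behrstock's inequality with the bounded geodesic image theorem \cite{MM2}.
\item[(P3)] For each domain $V$ and all $x,y$, there is a list of at most $K_0(d_V(x,y)+1)$ domains and annuli, properly contained in $V$, such that every domain or annulus $W\subsetneq V$ with $d_W(x,y)\ge K_0$ is contained in a member of the list \cite{MM2}.
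\item[(P4)] Let $K\ge K_0$. Up to additive and multiplicative constants, $d(x,y)$ is the sum of $[d_V(x,y)]_K$ over all domains and annuli \cite{MM2}. The Teichm\"uller distance $d_T(x,y)$ between the translates of a fixed hyperbolic structure is given by the same sum, with each nonzero annular term replaced by its logarithm \cite{Rafi}.
\item[(P5)] For each $L$, only finitely many curves $c$ satisfy $d_V(1,c)\le L$ for all domains and annuli $V$ cut by $c$ \cite{ChR}.
\end{enumerate}

\subsection{The model graph}
The set $\fS$ of heavy domains is closed under passing to larger domains. Let $\cK=\cK_\fS(S)$ be Vokes's graph for this set \cite{Vokes}. Its vertices are the multicurves that cut every heavy domain, and its edges add, remove, or flip a curve. The group $G$ acts on $\cK$. We regard $x\in G$ as the vertex $xP_0$.

Vokes proved that such graphs are hierarchically hyperbolic. As noted in \cite[\S3]{CR}, her proof does not require $\fS$ to be $\Mod(S)$--invariant. We record the consequences we need; see \cite[Corollaries 1.2 and 1.3]{Vokes}, \cite[Theorems 4.5 and 7.3]{BHS19}, and \cite[\S6]{Bow18}.

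\begin{theorem}\label{thm:model}
After enlarging $K_0$, the following hold.
\begin{enumerate}
\item For $K\ge K_0$, the distance $d_\cK(x,y)$ between two vertices agrees with $\sum_{V\in\fS}[d_V(x,y)]_K$ up to additive and multiplicative constants depending on $K$.
\item $\cK$ has a coarse median $\mu$ of rank at most $b$. For each $V\in\fS$, the projection $\pi_V(\mu(x,y,z))$ is uniformly close to all three sides of a geodesic triangle on $\pi_V(x),\pi_V(y),\pi_V(z)$.
\item Every asymptotic cone of $\cK$, with the limit of $\mu$ and after a bi-Lipschitz change of metric, is a complete median metric space of rank at most $b$.
\end{enumerate}
\end{theorem}

\begin{theorem}[{\cite[Proposition 4.8]{Bow18}}]\label{thm:bowditch}
Let $M$ be a complete median metric space of rank at most $b$. Let $D$ be a product of $b$ complete $\RR$--trees in which every point has valence at least $3$. Then every continuous injection $D\to M$ with closed image is a median homomorphism.
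\end{theorem}

From now on, fix a threshold $K$ that is much larger than $K_0$, the hyperbolicity constant, and the constant in Theorem \ref{thm:model}(2).

\subsection{Counting endpoints of paths}
For a finite symmetric set $\Sigma\subset G$ containing $1$, a \emph{$\Sigma$--path of length $r$} is a sequence $x_0,\dots,x_r$ in $G$ with $x_{i-1}^{-1}x_i\in\Sigma$ for all $i$. Two elements of $G$ can be far apart in the curve graph of an inadmissible torus. The next lemma says that a path \emph{within} $G$ can only travel between them slowly.

\begin{lemma}\label{lem:slow}
For every $\Sigma$ and $\eta>0$ there is a constant $B$ such that
\[d_W(x_0,x_r)\le\eta r+B\]
for every inadmissible torus $W$ and every $\Sigma$--path $x_0,\dots,x_r$.
\end{lemma}

\begin{proof}
Choose an integer $k\ge K_0/\eta$. Say that $x\in G$ is \emph{near} $W$ if $d_V(x,\partial W)\le L$ for every domain or annulus $V$ cut by $\partial W$. We take $L$ large in terms of $k$ and $\Sigma$. Then (P2) shows that if $x$ is not near $W$ and $y$ is within $k$ steps of $x$, then $d_W(x,y)\le K_0$.

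If $x$ is near $W$, then by (P5) the inadmissible torus $x^{-1}W$ belongs to a finite set independent of $x$ and $W$. Since $x$ preserves winding numbers, it takes the unique admissible curve of $x^{-1}W$ to the unique admissible curve $a_W$ of $W$. Hence $d_W(x,a_W)$ is bounded in terms of $L$.

So the first and last points of the path that are near $W$, if there are any, have uniformly close projections to $W$. Before the first and after the last, the projection moves at most $K_0$ in every $k$ steps.
\end{proof}

\begin{proposition}\label{prop:count}
For every $\Sigma$ and $\delta>0$ there is a $c>0$ such that the following holds for all sufficiently large $r$ and all $x\in G$. At most $e^{\delta r}$ elements $y$ are joined to $x$ by a $\Sigma$--path of length $r$ and satisfy $d_\cK(x,y)\le cr$.
\end{proposition}

\begin{proof}
Let $x=x_0,\dots,x_r=y$ be a $\Sigma$--path. Let $\mathcal I$ and $\mathcal A$ be the sets of inadmissible tori and of annuli, respectively, in which $x$ and $y$ are at least $K$ apart. Put
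\[D=1+\sum_{V\in\fS}[d_V(x,y)]_K,\qquad D_1=D+\sum_{W\in\mathcal I}d_W(x,y).\]
Below, $C$ denotes constants depending only on $(S,\phi)$ and $\Sigma$, and $C_\eta$ denotes constants that also depend on $\eta$.

\medskip\noindent{\bf Step 1: $|\mathcal I|\le CD$ and $|\mathcal A|\le CD_1$.}
Let $\mathcal L_0=\{S\}$, and let $\mathcal L_{k+1}$ be the union of the lists given by (P3) for the heavy members of $\mathcal L_k$. Then
\[|\mathcal L_{k+1}|\le K_0(K+1)|\mathcal L_k|+K_0D,\]
and $\mathcal L_k$ is empty once $k$ exceeds the complexity of $S$. Every domain properly containing a torus is heavy, so each member of $\mathcal I$ appears in some $\mathcal L_k$. This gives the first bound. Using the lists of all domains, heavy or not, gives the second.

\medskip\noindent{\bf Step 2: $D_1\le\eta r+C_\eta D$ for every $\eta>0$.}
For $W\in\mathcal I$, let $J_W$ be the set of times $i$ at which both $d_W(x,x_i)$ and $d_W(x_i,y)$ exceed $2K_0$. Let $s$ be the last time with $d_W(x,x_s)\le2K_0$, and let $s'\ge s$ be the first time with $d_W(x_{s'},y)\le2K_0$. All times strictly between them lie in $J_W$. So Lemma \ref{lem:slow} gives
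\[d_W(x,y)\le\eta|J_W|+C_\eta.\]

Suppose distinct tori $W,W'\in\mathcal I$ intersect. As $d_W(x,y)>2K_0$, some $z\in\{x,y\}$ has $d_W(z,\partial W')>K_0$, and then $d_{W'}(z,\partial W)\le K_0$ by (P1). Hence $d_{W'}(x_i,\partial W)>K_0$ for all $i\in J_{W'}$. Symmetrically, $d_W(x_i,\partial W')>K_0$ for all $i\in J_W$. By (P1), the sets $J_W$ and $J_{W'}$ are disjoint.

Each time therefore lies in at most $g$ of the sets $J_W$. Summing over $\mathcal I$ and using Step 1 gives $D_1\le g\eta r+C_\eta D$. Now replace $\eta$ by $\eta/g$.

\medskip\noindent{\bf Step 3: counting.}
By (P4), $\sum_{A\in\mathcal A}d_A(x,y)\le Cr$. Since $\log u\le\eta u+C_\eta$, Step 1 and (P4) give
\[d_T(x,y)\le CD_1+C\sum_{A\in\mathcal A}\log d_A(x,y)\le C\eta r+C_\eta D_1.\]
Apply Step 2 with a much smaller parameter, and then Theorem \ref{thm:model}(1). We find that for every $\eta>0$,
\[d_T(x,y)\le\eta r+C_\eta\big(d_\cK(x,y)+1\big).\]

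A Teichm\"uller ball of radius $R$ about an orbit point contains at most $Ce^{CR}$ orbit points. Indeed, hyperbolic lengths change by a factor of at most $e^{2R}$, the number of simple closed geodesics grows polynomially in their length, and a mapping class is determined up to finite ambiguity by the images of a filling system of curves. To finish, choose $\eta$ small in terms of $\delta$, and then choose $c$ small in terms of $C_\eta$.
\end{proof}

\section{From products of trees to tiles}\label{sec:trees}

In this section, $(S',\phi')$ is a second framed surface of genus at least $8$, and primes denote the objects associated to it. We consider $\rho$--coarse embeddings $f\colon G\to G'$ under the assumption that
\[w(S)\ge w(S').\]
In particular $b\ge b'$. We enlarge $K_0$ and $K$ so that they serve both surfaces.

A \emph{free pair on $U$} is a pair $\bu$ of elements of $G$, supported on $U$, that generate a free group of rank two. A \emph{random word of length $m$} in $\bu$ is a product of $m$ independent, uniformly chosen members of $\bu$. It is uniformly distributed on $2^m$ elements.

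An event holds \emph{with high probability} if its probability tends to $1$ as $m\to\infty$. The convergence is required to be uniform in the $\rho$--coarse embedding $f$, in the base point $x\in G$, and in any lengths chosen from $[m,2m]$. All other data, such as the free pairs, are held fixed.

\subsection{Random squares}
Let $y_{00},y_{01},y_{10},y_{11}$ be vertices of $\cK'$. A heavy domain $V$ of $S'$ is a \emph{first wall} for these points if, in $\sC(V)$, geodesics $[y_{00},y_{01}]$ and $[y_{10},y_{11}]$ joining their projections are at least $K/3$ apart. It is a \emph{second wall} if the same holds for $[y_{00},y_{10}]$ and $[y_{01},y_{11}]$.

\begin{lemma}\label{lem:corners}
Every first wall $V$ is disjoint from every second wall $W$.
\end{lemma}

\begin{proof}
Geodesic quadrilaterals in $\sC(V)$ are thin, so $V\ne W$. Suppose they intersect. After exchanging their roles if necessary, $\partial W$ cuts $V$. One of the two geodesics $[y_{i0},y_{i1}]$ in $\sC(V)$ is more than $K_0$ from $\pi_V(\partial W)$. Then $d_W(y_{i0},y_{i1})\le K_0$ by (P2), which is impossible for a second wall.
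\end{proof}

To find walls, we use the points
\begin{equation}\label{eq:gates}
p=\mu(y_{00},y_{01},y_{10}),\qquad p'=\mu(y_{10},y_{11},p).
\end{equation}
For four points of a tree, these formulas give the endpoints of the shortest segment from $[y_{00},y_{01}]$ to $[y_{10},y_{11}]$, and they give $p=p'$ if those geodesics meet. By tree approximation and Theorem \ref{thm:model}(2), every heavy domain $V$ with $d_V(p,p')\ge K/2$ is a first wall.

\begin{proposition}\label{prop:square}
Let $U_1,\dots,U_b$ be pairwise disjoint heavy domains of $S$, and let $\bu_i$ be a free pair on $U_i$. Let $a_1,a_2$ be independent random words in $\bu_1,\bu_2$ of lengths $m_1,m_2\in[m,2m]$. Put $y_{ij}=f(xa_1^ia_2^j)$ for $i,j\in\{0,1\}$, and define $p,p'$ by \eqref{eq:gates}. There is a $c>0$ such that for every $\epsilon>0$, with high probability,
\[d_{\cK'}(y_{00},y_{10})\ge cm\quad\text{and}\quad d_{\cK'}(p,y_{00})+d_{\cK'}(p',y_{10})\le\epsilon m.\]
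\end{proposition}

\begin{proof}
For $N\ge1$, let $T_N$ be the rooted binary tree with $N^2$ generations and edges of length $1/N$. Give $T_N^b$ the maximum metric. Put $m_i=m$ for $i\ge3$, and let $\ell_i=\lfloor m_i/N\rfloor$.

Label the edges of the $i$th copy of $T_N$ by independent random words of length $\ell_i$ in $\bu_i$. Let $\lambda_i(v)$ be the product of the labels from the root to the vertex $v$. For a tuple of vertices $q=(q_1,\dots,q_b)$, set
\[\Phi(q)=f\big(x\,\lambda_1(q_1)\cdots\lambda_b(q_b)\big).\]

\begin{claim}\label{claim:bilip}
There are $c_1,C_1>0$, independent of $N$, such that for each fixed $N$, with high probability,
\[c_1m\,d(q,q')\le d_{\cK'}(\Phi(q),\Phi(q'))\le C_1m\,d(q,q')\quad\text{for all }q,q'.\]
\end{claim}

\begin{proof}
It suffices to treat one pair $q\ne q'$. Write $d(q,q')=k/N$ and $r=\lfloor 2bkm/N\rfloor$. Letters from different free pairs commute, so the arguments of $f$ in $\Phi(q)$ and $\Phi(q')$ differ by a word of length at most $r$ in the letters and their inverses. Hence $\Phi(q)$ and $\Phi(q')$ are joined by a $\Sigma$--path of length $r$ in $G'$, where $\Sigma$ depends only on $\rho$ and the free pairs. This gives the upper bound.

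For the lower bound, choose $i$ with $d(q_i,q_i')=k/N$. After exchanging $q$ and $q'$, the vertex $q_i'$ lies at least $k/2$ generations below the last common ancestor of $q_i$ and $q_i'$. Condition on all labels except those between this ancestor and $q_i'$. Then $\Phi(q)$ is determined. For large $m$, the argument of $f$ in $\Phi(q')$ is uniformly distributed on at least $2^{k\ell_i/2}\ge2^{r/8b}$ elements.

The fibers of $f$ have uniformly bounded size. Apply Proposition \ref{prop:count} to $G'$, with $e^\delta<2^{1/8b}$, and let $c_0$ be the resulting constant. The probability that $d_{\cK'}(\Phi(q),\Phi(q'))\le c_0r$ is then at most a constant times $e^{\delta r}2^{-r/8b}$, which tends to $0$.
\end{proof}

For $i=1,2$, choose a vertex $v_i$ in the $N$th generation of the $i$th tree. We may couple the labels with $a_1,a_2$ so that $\lambda_i(v_i)$ is an initial subword of $a_i$ omitting fewer than $N$ letters. Taking $N=1$ in the claim proves the first inequality.

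Suppose that for some $\epsilon$, the second inequality fails with probability bounded below along a sequence of instances with $m\to\infty$. For each $N$ we can then choose an instance with $m\ge N^2$, and an outcome for which the second inequality fails while the conclusion of Claim \ref{claim:bilip} holds.

Rescale $\cK'$ by $1/m$, base it at $f(x)$, and take an ultralimit as $N\to\infty$. The rooted trees $T_N$ converge to a complete $\RR$--tree $T$. Every point of $T$ has valence at least $3$, because $T_N$ branches at intervals of length $1/N$ and has depth $N$. The maps $\Phi$ converge to a bi-Lipschitz embedding of $T^b$ in an asymptotic cone of $\cK'$. Its image is complete, hence closed. Since $b'\le b$, Theorems \ref{thm:model}(3) and \ref{thm:bowditch} show that it is a median homomorphism.

The points $y_{ij}$ converge to the images of the corners $q_{ij}$ of a coordinate rectangle in $T^b$. There $\mu(q_{00},q_{01},q_{10})=q_{00}$ and $\mu(q_{10},q_{11},q_{00})=q_{10}$. So $p$ has the same limit as $y_{00}$, and $p'$ has the same limit as $y_{10}$. This contradicts the failure of the second inequality.
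\end{proof}

\subsection{Random domains}
Given $x\in G$, a free pair $\bu$, and a length $m$, we define a random heavy domain $V(x,\bu,m)$ of $S'$. First choose a random word $a$ of length $m$ in $\bu$. Then choose $V\in\fS'$ with probability proportional to
\[[d_V(f(x),f(xa))]_K.\]
If all of these numbers vanish, take $V=S'$.

\begin{proposition}\label{prop:disjoint}
Let $U_1,\dots,U_b$ be pairwise disjoint heavy domains of $S$. For $i=1,2$, let $s_i\in G$, and let $\bu_i$ be a free pair such that $s_i\bu_is_i^{-1}$ is supported on $U_i$. For $m_1,m_2\in[m,2m]$, independent samples of $V(xs_1,\bu_1,m_1)$ and $V(xs_2,\bu_2,m_2)$ are disjoint with high probability.
\end{proposition}

\begin{proof}
Let $a_1,a_2$ be the words used for the two samples. Apply Proposition \ref{prop:square} to the conjugates $s_ia_is_i^{-1}$, choosing any free pairs on the remaining $U_i$. The points $y=f(xs_1)$ and $y'=f(xs_1a_1)$ are a bounded distance from $y_{00}$ and $y_{10}$. So for every $\epsilon>0$, with high probability,
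\[\sum_{V\in\fS'}[d_V(y,y')]_K\ge c'm\quad\text{and}\quad d_{\cK'}(y,p)+d_{\cK'}(y',p')\le\epsilon m,\]
where $c'>0$ does not depend on $\epsilon$.

If $d_V(y,y')\ge K$ and $d_V(p,p')<K/2$, then $d_V(y,p)+d_V(y',p')\ge d_V(y,y')/2$. Hence
\[d_V(y,y')\le4[d_V(y,p)]_{K/4}+4[d_V(y',p')]_{K/4}.\]
By Theorem \ref{thm:model}(1), such domains contribute at most $C\epsilon m+C$ to the sum above. As $\epsilon$ is arbitrary, the first sample satisfies $d_V(p,p')\ge K/2$ with high probability, and so is a first wall. Symmetrically, the second sample is a second wall with high probability. Now apply Lemma \ref{lem:corners}.
\end{proof}

\begin{proposition}\label{prop:tilemap}
If $f\colon G\to G'$ is a $\rho$--coarse embedding and $w(S)\ge w(S')$, then $w(S)=w(S')$. Moreover, there is a map $\psi\colon\cT(S)\to\cT(S')$ with the following properties for every tile $U$.
\begin{enumerate}
\item If $\bu$ is a free pair on $U$, then $V(x,\bu,m)\subseteq\psi(xU)$ with high probability.
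\item There is a finite set $\mathcal V_U$ of tiles of $S'$, depending only on $U$ and $\rho$, such that $f(x)^{-1}\psi(xU)\in\mathcal V_U$ for all $x\in G$.
\end{enumerate}
\end{proposition}

\begin{proof}
Tiles exist by Lemma \ref{lem:manytiles}. Fix a tile $U$, a pinning of $U$, and a free pair on $U$ and on each member of the pinning. For each of these pairs, independently sample a random domain with base point $x$ and length $m$. By Proposition \ref{prop:disjoint}, with high probability the samples satisfy all of the disjointness conditions of Definition \ref{def:tile}. If $\sigma=0$, this gives $w(S')\ge2b$. If $\sigma=1$, Lemma \ref{lem:heptagon} gives $w(S')\ge2(b-2)+5$. So $w(S')=w(S)$.

Now let $s\in G$, and let $\bu,\bu'$ be free pairs such that $\bu$ and $s\bu's^{-1}$ are supported on $U$. Let $m'\in[m,2m]$. With high probability, the samples taken from the pinning of $U$ form a common pinning of two independent samples $V(x,\bu,m)$ and $V(xs,\bu',m')$. By Lemma \ref{lem:pinning},
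\begin{equation}\label{eq:agree}
\sum_{Z\in\cT(S')}\mathbb P\big(V(x,\bu,m)\subseteq Z\big)\,\mathbb P\big(V(xs,\bu',m')\subseteq Z\big)\longrightarrow1.
\end{equation}
Here we have used that a heavy domain lies in at most one tile.

Take $s=1$ and $\bu'=\bu$ in \eqref{eq:agree}. The case $m'=m$ shows that a single tile contains $V(x,\bu,m)$ with high probability. The case $m'=m+1$ shows that this tile is the same for all $m\ge m_0$, where $m_0$ depends only on $\bu$ and $\rho$. Call it $\psi(x,\bu)$. The general case of \eqref{eq:agree} gives $\psi(x,\bu)=\psi(xs,\bu')$. Taking $x=1$, we see that $\psi(s,\bu')$ depends only on the tile supporting $s\bu's^{-1}$. This defines $\psi$ and proves (1).

For (2), fix a free pair on $U$. The tile $\psi(xU)$ contains a domain $V$ with $d_V(f(x),f(xa))\ge K$ for some word $a$ of length $m_0$. The element $f(x)^{-1}f(xa)$ has length bounded in terms of $U$ and $\rho$. By (P4) there are only finitely many possibilities for $f(x)^{-1}V$, and each lies in at most one tile.
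\end{proof}

\section{From tiles to separating curves}\label{sec:curves}

Now let $f\colon G\to G'$ be a $\rho$--coarse equivalence with coarse inverse $\bar f$. Proposition \ref{prop:tilemap}, applied to $f$ or to $\bar f$, shows that $w(S)=w(S')$. It therefore applies to both maps, and gives maps $\psi$ and $\bar\psi$ on tiles.

For subsets of $G$ or $G'$, write $A\preceq B$ if $A$ lies in a bounded neighborhood of $B$, and write $A\approx B$ if also $B\preceq A$. For subgroups, $A\preceq B$ means that $A\cap B$ has finite index in $A$. The intersection of bounded neighborhoods of two subgroups lies in a bounded neighborhood of their intersection \cite[Lemma 2.2]{MSW}. So for finitely many subgroups $H_i\le G$ and $H_i'\le G'$,
\begin{equation}\label{eq:intersect}
f(H_i)\approx H_i'\text{ for all }i\quad\Longrightarrow\quad f\Big(\bigcap H_i\Big)\approx\bigcap H_i'.
\end{equation}
All stabilizers below are taken in $G$ or $G'$.

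\subsection{Inverting the map on tiles}

\begin{proposition}\label{prop:bijection}
The map $\psi$ is a bijection with inverse $\bar\psi$. Two tiles are disjoint if and only if their images are. For each tile $U$ we have $f(\Stab U)\approx\Stab\psi(U)$.
\end{proposition}

\begin{proof}
By Proposition \ref{prop:tilemap}(2), the set $f(\Stab U)$ lies in finitely many right cosets of $\Stab\psi(U)$. Thus $f(\Stab U)\preceq\Stab\psi(U)$.

We next make two observations about a pair of disjoint tiles $U,U'$.

\medskip\noindent{\bf (a)} \emph{If $U$ and $U'$ belong to a family of $b$ disjoint heavy domains, then $\psi(U)$ and $\psi(U')$ are distinct members of such a family.} Sample a random domain for each member of the family. With high probability the samples are disjoint, and those for $U$ and $U'$ are dense in $\psi(U)$ and $\psi(U')$.

\medskip\noindent{\bf (b)} \emph{In general, $\psi(U)$ and $\psi(U')$ are equal or disjoint.} Let $\bu$ be a free pair on $U$. Each word $a$ in $\bu$ preserves $U'$, so $f(a)^{-1}\psi(U')\in\mathcal V_{U'}$. Hence the sum of $[d_V(f(a),\partial\psi(U'))]_{K/2}$, over the domains $V$ cut by $\partial\psi(U')$, is bounded independently of $a$. By the triangle inequality, these domains contribute a bounded amount to $\sum_{V\in\fS'}[d_V(f(1),f(a))]_K$. The whole sum grows linearly with high probability, by Proposition \ref{prop:square}. So some heavy domain $V\subseteq\psi(U)$ is not cut by $\partial\psi(U')$. It is then contained in $\psi(U')$ or disjoint from it, and (b) follows from Lemma \ref{lem:block}.

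\medskip
Put $\theta=\bar\psi\psi$. For every tile $U$ we have $\Stab U\preceq\Stab\theta(U)$. By Lemma \ref{lem:support}, $\Stab U$ contains elements that are pseudo-Anosov on $U$ and on each heavy component of $U^c$. So $\partial\theta(U)$ misses all of these domains. If $\theta(U)$ meets $U$, then it contains $U$, and so equals $U$. Otherwise it lies in a component of $U^c$, which is then heavy, and so it equals that component.

Suppose $Z=\theta(U)$ is a component of $U^c$. Then $Z^c$ is connected and has weight greater than $2$. The same alternative, applied to $Z$, shows that $\theta(Z)=Z$. Now $U$ belongs to a family of $b$ disjoint heavy domains. Exactly one member lies in $Z$, since $w(Z)=2$ and the family cannot be enlarged. Replace that member by $Z$. Applying (a) twice shows that $\theta(U)\ne\theta(Z)$, a contradiction.

So $\bar\psi\psi$ is the identity, and by symmetry so is $\psi\bar\psi$. The remaining assertions follow from (b) and the first paragraph, applied to both $f$ and $\bar f$.
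\end{proof}

\subsection{Recognizing large sides}
A \emph{half} of $S$ is a connected subsurface $Y$ such that $Y^c$ is connected, $(Y^c)^c=Y$, and both $Y$ and $Y^c$ contain tiles. For a set $\mathcal F$ of tiles, let $\mathcal F^\perp$ be the set of tiles disjoint from all members of $\mathcal F$.

\begin{lemma}\label{lem:halves}
There is an inclusion-preserving bijection $\psi$ from the halves of $S$ to those of $S'$, with inclusion-preserving inverse, such that $\cT(\psi Y)=\psi(\cT(Y))$ and $\psi(Y^c)=(\psi Y)^c$.
\end{lemma}

\begin{proof}
We claim that a set $\mathcal F$ of tiles equals $\cT(Y)$ for a half $Y$ if and only if $\mathcal F^{\perp\perp}=\mathcal F$ and both $\mathcal F$ and $\mathcal F^\perp$ are nonempty with connected union. These conditions depend only on which tiles are disjoint, so the lemma follows from the claim and Proposition \ref{prop:bijection}.

If $Y$ is a half, the conditions hold by Lemma \ref{lem:fill}, and $\cT(Y)^\perp=\cT(Y^c)$. Conversely, let $Y_1$ and $Y_2$ be the spans of $\mathcal F$ and $\mathcal F^\perp$. They are connected and disjoint. The component of $Y_1^c$ containing $Y_2$ is spanned by its tiles, which all lie in $\mathcal F^\perp$. So this component is $Y_2$. Likewise $Y_1$ is a component of $Y_2^c$. Every boundary curve of either subsurface therefore has $Y_1$ on one side and $Y_2$ on the other. Hence $Y_2=Y_1^c$ and $Y_1=Y_2^c$, and $\cT(Y_1)=\mathcal F^{\perp\perp}=\mathcal F$.
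\end{proof}

A half $Y$ is \emph{large} if one of $Y,Y^c$ contains two disjoint tiles and the other contains three. The map $\psi$ preserves this property. By Lemma \ref{lem:manytiles}, a side $Y$ is a large half whenever both $Y$ and $Y^c$ have genus at least $3$, since one of them then has genus at least $4$.

To count boundary curves, we remove pairs of pants. A \emph{cuff} of a half $Y$ is a pair of pants $P\subset Y$ such that $Y\setminus\overline P$ is connected and contains a tile, and the set $I(P)$ of curves common to $\partial P$ and $\partial Y$ is nonempty. Then $Y\setminus\overline P$ is again a half.

\begin{lemma}\label{lem:cuff}
Let $Y$ be a half containing $k\ge2$ disjoint tiles, and let $c$ be a curve of $\partial Y$. Then either $Y$ has a cuff with $I(P)=\{c\}$, or there are $2k-1$ curves of $\partial Y$, any two of which form the set $I(P)$ for some cuff.
\end{lemma}

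\begin{proof}
Cut $Y$ along the boundaries of the $k$ tiles. Let $U$ be the one of these tiles that is farthest, in the dual graph, from the piece adjacent to $c$. Then a single component $R$ of $Y\setminus\overline U$ contains the other $k-1$ tiles and has $c$ in its boundary. The subsurface $Y_0=Y\setminus\overline R$ is connected and contains $U$.

Suppose that $R$ has positive genus, contains a puncture, or shares at least two curves with $Y_0$. Choose an arc in $R$ from $c$ to itself that is, respectively, nonseparating, encircles a puncture, or encircles one of the shared curves. This arc and $c$ determine a pair of pants $P\subset R$ with $I(P)=\{c\}$. In each case $R\setminus\overline P$ is connected and adjacent to $Y_0$, so $P$ is a cuff.

Otherwise $R$ is planar, has no punctures, and shares exactly one curve with $Y_0$. The tiles in $R$ are not tori, so $|\chi(R)|\ge2(k-1)$. Thus at least $2k-1$ boundary curves of $R$ lie in $\partial Y$. An arc in $R$ joining any two of them determines a cuff.
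\end{proof}

\begin{proposition}\label{prop:largesides}
A large half $Y$ is a side if and only if, for all halves $Y^-\subsetneq Y\subsetneq Y^+$, infinitely many halves lie between $Y^-$ and $Y^+$. Consequently $\psi$ restricts to a bijection between the large sides of $S$ and those of $S'$.
\end{proposition}

\begin{proof}
Suppose $\partial Y$ is a single curve $c$. If $c$ were a boundary curve of $Y^-$, then $Y^c$ would be a component of the connected subsurface $(Y^-)^c$, and so $Y^-=Y$. Similarly $c$ is not a boundary curve of $Y^+$. Hence $c$ lies in the subsurface $Y^+\setminus\overline{Y^-}$, which therefore contains a curve $e$ crossing $c$. The subsurfaces $T_e^j(Y)$, for $j\in\ZZ$, are distinct halves between $Y^-$ and $Y^+$.

Now suppose $\partial Y$ is disconnected. The condition is unchanged by taking complements, so assume that $Y$ contains two disjoint tiles and $Y^c$ contains three. By Lemma \ref{lem:cuff}, $Y$ has a cuff $P$ such that $I(P)$ has at most two elements and omits some curve $c$ of $\partial Y$. Applying the lemma to $Y^c$ and $c$ gives a cuff $Q$ of $Y^c$ with $I(P)\cap I(Q)=\emptyset$.

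Put $Y^-=Y\setminus\overline P$ and $Y^+=(Y^c\setminus\overline Q)^c$. The components of $Y^+\setminus\overline{Y^-}$ are the two pairs of pants $P$ and $Q$. Any half between $Y^-$ and $Y^+$ thus has its boundary in $\partial Y^-\cup\partial Y^+$, so there are only finitely many.
\end{proof}

\subsection{Extending to all separating curves}
Small sides may contain no tiles at all. We detect them through the subgroups that they support.

For a domain $X$, let $\Fix(X)$ be the group of elements of $G$ that act trivially on $H_1(S;\ZZ/3)$ and fix every curve in $X$. Mapping classes acting trivially on $H_1(S;\ZZ/3)$ are pure \cite{Iva}. So if such an element preserves a subsurface, it fixes each boundary curve; and if it fixes a system of curves filling $X$, it fixes every curve in $X$. For a separating curve $c$, a nontrivial power of $T_c$ lies in $\Fix(X)$ if and only if $c\cap X=\emptyset$.

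\begin{lemma}\label{lem:fix}
Let $\mathcal D$ be a nonempty family of large sides with connected union and with span $X$. Then $\psi(\mathcal D)$ has connected union, and its span $X'$ satisfies $f(\Fix X)\approx\Fix X'$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:halves}, $\psi$ preserves disjointness of halves in both directions. This gives the first assertion.

Let $D$ be a large side. By Lemma \ref{lem:fill}, there is a finite set $\mathcal F\subset\cT(D)$ such that boundary curves of $\mathcal F$ fill $D$ and boundary curves of $\psi(\mathcal F)$ fill $\psi D$. Then $\Fix D$ has finite index in $\bigcap_{U\in\mathcal F}\Stab U$, and likewise for $\psi D$. So $f(\Fix D)\approx\Fix\psi D$ by Proposition \ref{prop:bijection} and \eqref{eq:intersect}.

Finally, choose finitely many $D_i\in\mathcal D$ that span $X$ and whose images span $X'$. Then $\Fix X=\bigcap\Fix D_i$ and $\Fix X'=\bigcap\Fix\psi D_i$. Apply \eqref{eq:intersect} again.
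\end{proof}

Call a side \emph{ample} if it contains a large side. Every side of genus at least $3$ is ample. The large sides contained in an ample side $Y$ have connected union and span $Y$, by the proof of Lemma \ref{lem:fill}.

\begin{proposition}\label{prop:ample}
For each ample side $Y$ of $S$, there is a unique ample side $Y'$ of $S'$ such that $\psi$ maps the large sides contained in $Y$ onto those contained in $Y'$.
\end{proposition}

\begin{proof}
Uniqueness holds because these large sides span $Y'$. If $Y$ is large, take $Y'=\psi Y$.

Otherwise $Y^c$ has genus at most $2$. Indeed, $Y$ contains two disjoint tiles, so it is large if $Y^c$ has genus at least $4$; and if $Y^c$ has genus $3$, then $Y$ has genus at least $5$ and is again large. So $Y$ has genus at least $6$. Choose disjoint sides $D_1,D_2\subset Y$ of genus at least $3$ whose complement in $Y$ is a pair of pants. Both are large.

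Let $X'$ be the span of the images of the large sides in $Y$. It is connected, and $f(\Fix Y)\approx\Fix X'$ by Lemma \ref{lem:fix}. The group $\Fix Y$ contains $T_{\partial Y}$, so $\Fix X'$ is infinite and $X'\ne S'$. Join the disjoint sides $\psi D_1$ and $\psi D_2$ by an arc in $X'$. A regular neighborhood of their union with this arc has one boundary curve, which is essential and non-peripheral because $X'\ne S'$. We obtain a side $Y'\subseteq X'$ containing $\psi D_1$ and $\psi D_2$.

Let $X$ be the span of the preimages of the large sides in $Y'$. By Lemma \ref{lem:fix},
\[f(\Fix Y)\approx\Fix X'\le\Fix Y'\approx f(\Fix X).\]
So a power of $T_{\partial Y}$ lies in $\Fix X$, and $X$ misses $\partial Y$. As $X$ is connected and contains $D_1$ and $D_2$, it equals $Y$. The display now shows that $\Fix X'$ has finite index in $\Fix Y'$. So a power of $T_{\partial Y'}$ lies in $\Fix X'$, which forces $X'=Y'$. The equalities $X=Y$ and $X'=Y'$ give the required property.
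\end{proof}

By symmetry, $Y\mapsto Y'$ is an isomorphism between the partially ordered sets of ample sides, and we continue to denote it by $\psi$. Let $\sC_s(S)$ be the complex of separating curves.

\begin{proposition}\label{prop:homeo}
There is a homeomorphism $h\colon S\to S'$ such that $h(\partial Y)=\partial\psi Y$ for every ample side $Y$.
\end{proposition}

\begin{proof}
Every separating curve has a side of genus at least $4$, which is ample. If both of its sides are ample, then both are large, and their images are complementary. So $\partial Y\mapsto\partial\psi Y$ is a well-defined bijection between the separating curves of $S$ and those of $S'$.

Let $c$ and $e$ be disjoint separating curves, bounding disjoint sides $A$ and $B$. If $A$ is ample, then $A\subseteq B^c$ gives $\psi A\subseteq\psi(B^c)$, so the images of $c$ and $e$ are disjoint. The same holds if $B$ is ample. Otherwise both have genus at most $2$. Choose a side $E\supset A$ of genus $3$ that is disjoint from $B$. Then $(\psi E)^c\subseteq\psi(A^c)$ and $\psi E\subseteq\psi(B^c)$. The images of $c$ and $e$ therefore lie in the closures of opposite sides of $\partial\psi E$, and are again disjoint. By symmetry we have an isomorphism $\sC_s(S)\to\sC_s(S')$.

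Comparing dimensions gives $2g+n=2g'+n'$. Next, a side $Y$ is maximal among ample sides exactly when $Y^c$ is a torus or a twice-punctured disk. For a disk, $\Fix Y$ is virtually cyclic. For a torus it contains $\ZZ^2$, generated by $T_{\partial Y}$ and a power of an admissible twist. Since $f(\Fix Y)\approx\Fix\psi Y$ by Lemma \ref{lem:fix}, the isomorphism preserves boundaries of tori. The largest number of disjoint tori is the genus, so $g=g'$ and $n=n'$.

Kida proved that in genus at least $3$, the natural map $\Mod^\pm(S)\to\operatorname{Aut}\sC_s(S)$ is an isomorphism \cite[Theorem 1.2]{Kida}. This provides $h$.
\end{proof}

\subsection{Rigidity}

\begin{proof}[Proof of Theorem \ref{mainthm:maps}]
Let $h$ be given by Proposition \ref{prop:homeo}. Independently of $f$, fix large sides $D_1,\dots,D_r$ whose boundaries fill $S$. Fix also finite sets $\mathcal F_j\subset\cT(D_j)$ that have connected union and span $D_j$.

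Let $x\in G$, and let $X_j$ be the span of $\psi(x\mathcal F_j)$. It is contained in $\psi(xD_j)$, and
\[\psi(x\mathcal F_j)^\perp=\cT\big(\psi(xD_j)^c\big).\]
By Lemma \ref{lem:fill}, the component of $X_j^c$ containing $\psi(xD_j)^c$ is spanned by its tiles, so it equals $\psi(xD_j)^c$. Hence $hx(\partial D_j)$ is a boundary curve of $X_j$.

By Proposition \ref{prop:tilemap}(2), the subsurface $f(x)^{-1}X_j$ belongs to a finite set depending only on $\rho$. The same is then true of the curve $f(x)^{-1}hx(\partial D_j)$. Since the curves $\partial D_j$ fill $S$, there is a finite set $E$ of isotopy classes of homeomorphisms $S\to S'$, depending only on $\rho$, such that
\begin{equation}\label{eq:final}
f(x)^{-1}hx\in E\quad\text{for all }x\in G.
\end{equation}
Put $h_0=f(1)^{-1}h\in E$. Then $f(x)^{-1}f(1)h_0xh_0^{-1}\in EE^{-1}$ for all $x$, which is the required bound.

It remains to see that $h_0$ is framed. The bound shows that $G'$ contains a finite-index subgroup of $h_0Gh_0^{-1}$. So for every admissible curve $a$, a power of $T_{h_0(a)}$ lies in $G'$, and $h_0(a)$ is admissible. Now apply Lemma \ref{lem:determines} to the pullback of $\phi'$ by $h_0$, negated if $h_0$ reverses orientation.
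\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm:groups}]
Conjugation by any $h\in\FMod^\pm(S,\phi)$ is an automorphism of $G$, at bounded distance from $x\mapsto hx$. By \eqref{eq:final}, every quasi-isometry $f$ of $G$ satisfies $d(f(x),h_fx)\le C$ for some $h_f\in\FMod^\pm(S,\phi)$, where $C$ depends only on the quasi-isometry constants.

The element $h_f$ is unique. Indeed, if $d(hx,x)$ is bounded on $G$, then $h$ has finitely many $G$--conjugates. It therefore commutes with a power of each separating twist, so it fixes every separating curve and is trivial. By uniqueness, $f\mapsto h_f$ is an isomorphism from the quasi-isometry group of $G$ to $\FMod^\pm(S,\phi)$.

Let $q\colon\Lambda\to G$ be a quasi-isometry with quasi-inverse $\bar q$. The maps $f_\lambda(x)=q(\lambda\bar q(x))$, for $\lambda\in\Lambda$, are quasi-isometries with uniform constants, and $\lambda\mapsto h_{f_\lambda}$ is a homomorphism. It stays a bounded distance from the quasi-isometry $\lambda\mapsto q(\lambda\bar q(1))$. So its kernel is finite and its image has finite index.
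\end{proof}

\begin{proof}[Proof of Corollary \ref{maincor:strata}]
By \cite[Theorem A]{CS}, the monodromy groups of the two components, with the zeros labeled, are the framed mapping class groups of the associated framings. Forgetting the labels changes these groups only by finite index. If they are quasi-isometric, Theorem \ref{mainthm:maps} gives a framed homeomorphism.

The loop around a zero of order $k$, oriented with the surface on its left, has winding number $-1-k$. So the two components have the same genus and the same orders of zeros. If all orders are even, the framings also have the same Arf invariant, which is the parity of the spin structure. These data determine a non-hyperelliptic component \cite{KZ}.
\end{proof}

\end{document}
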